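# THE STRUCTURE THEOREM FOR IWASAWA MODULES: EXACT RANGE AND OPTIMAL ERROR TERM

Claude

*Autonomous unpublished manuscript*

**Introduction**

Fix a prime $p$ and an infinite compact $p$-adic Lie group $G$, and write $\Lambda=\Lambda(G)=\mathbb Z_p[[G]]$ for its Iwasawa algebra. The codimension $j(M)$ of a finitely generated $\Lambda$-module $M$ is the least $i$ with $\operatorname{Ext}^i_\Lambda(M,\Lambda)\neq0$. The module is torsion if $j(M)\ge1$, and pseudo-null if $j(M)\geq 2$. Let $M_{\rm o}$ be its largest pseudo-null submodule. Building on work of Venjakob [Ven] and Chamarie [Ch], Coates, Schneider and Sujatha [CSS] proved that, if $G$ is $p$-valued, every finitely generated torsion module fits into an exact sequence

$$(*)\qquad 0\longrightarrow\bigoplus_{i=1}^m\Lambda/L_i\longrightarrow M/M_{\rm o}\longrightarrow Z\longrightarrow0,$$

where the $L_i$ are non-zero left ideals and $Z$ is pseudo-null.

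Two questions suggest themselves: for which groups is this true, and how small can the error term $Z$ be made? Chamarie's theory concerns maximal orders. Ardakov [Ard1, §4.1] showed that $\Lambda$ is a maximal order whenever $G$ is torsion free, but this can fail for groups with torsion, even when $\Lambda$ is prime [AB2, §4.4]. As for $Z$, the arguments of [Ch] and [CSS] work modulo pseudo-null modules, and so give no information beyond $j(Z)\ge2$.

In this paper we answer both questions for every $G$. Let $e(G)$ be the least dimension of a non-zero ideal in the $\mathbb Q_p$-Lie algebra of $G$, and put
$$c(G)=\max\{2,e(G)\}.$$
We write $\mu(M)=0$ if $M/pM$ is pseudo-null. We fix a small open normal subgroup $H$ as in the Notation below, and put $R=\Lambda(H)$. An $R$-module is *bounded* if its annihilator is non-zero. Let $\mathfrak b=\mathfrak b(M)$ be the annihilator in $R$ of the largest bounded $R$-submodule of $M/M_{\rm o}$. Thus $\mathfrak b\ne0$, and $\mathfrak b=R$ when $M$ is completely faithful in the sense of [CSS, §4].

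**Structure Theorem:** *Let $G$ be an infinite compact $p$-adic Lie group and $M$ a finitely generated torsion $\Lambda(G)$-module. Assume either that $G$ has no finite normal subgroup of order divisible by $p$, or that $\mu(M)=0$. Then there is a sequence $(*)$ in which $Z$ is pseudo-null, and moreover:*

*(i) $\mathfrak a\mathfrak bZ=0$ for some two-sided ideal $\mathfrak a$ of $R$ with $j(R/\mathfrak a)\ge c(G)$;*

*(ii) $j(p^nZ)\ge c(G)$ for large $n$, and $j(Z)\ge c(G)$ if $\mu(M)=0$;*

*(iii) $m=1$ if $\mu(M)=0$ and $e(G)\ge2$.*

For example, if $G=SL_n(\mathbb Z_p)$ with $n\ge 2$ and $\mu(M)=0$, one summand suffices and the error term has codimension at least $n^2-1$. For $e(G)\geq 2$ we shall also see that every module with $\mu=0$, pseudo-null modules included, has a presentation with one generator and two relations up to codimension $e(G)$ (Prop. 5.1). When $e(G)=1$, as for $GL_2(\mathbb Z_p)$, the new information about $Z$ is contained in (i), and we make it explicit in §7. We do not address the question in [CSS] of whether the $L_i$ can be chosen principal.

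The hypotheses and the bounds are best possible for each individual group.

**Optimality Theorem:** *Let $G$ be any infinite compact $p$-adic Lie group.*

*(a) If $G$ has a finite normal subgroup of order divisible by $p$, some finitely generated torsion module admits no sequence $(*)$ with $Z$ pseudo-null.*

*(b) There is a finitely generated torsion module with $\mu=0$ for which $j(Z)\le c(G)$ in every sequence $(*)$.*

*(c) There is a finitely generated torsion module for which $j(Z)\le2$ in every sequence $(*)$.*

The passage to general groups in §2 combines [CSS] with Maschke's averaging argument and a theorem of Ardakov and Brown [AB1]. The main new tool is in §3: for a generic element $v$ of any finitely generated module $M$, the annihilator of $v$ kills $M/\Lambda v$ up to a finite module. The model for such statements is Stafford's work on Weyl algebras [Sta] (see also [AMP]). Our proof starts instead from the behaviour of initial forms under adic perturbation, which was studied for commutative rings in [Eis] and [ST].

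It then remains to bound the codimension of two-sided ideals. The bounds of [AWZ] and [AW] do not suffice, and we prove the one we need in §4. Conjugation by $p^r$-th powers, growth rates, and the reduction by Goldie rank are borrowed there from [AWZ] and [Ard2]; compare also Chai's rigidity theorem [Chai]. The argument by minimal support in Lemma 4.4 goes back to Martindale [Mar]. The two theorems are proved in §5 and §6.

**Notation:** Modules are finitely generated left modules unless stated otherwise, and $j(0)=\infty$. Let $\mathfrak g$ be the Lie algebra of $G$, and put $d=\dim G$ and $e=e(G)$. We fix an open normal uniform subgroup $H$ of $G$ with $[H,H]\subseteq H^{p^2}$, and put $k=[G:H]$. The Lie lattice of $H$ is $\mathfrak h$, so that $\exp:\mathfrak h\to H$ is a bijection [DDMS]. We write $\mathfrak m$ for the maximal ideal of $R=\Lambda(H)$, and $\Omega=R/pR$. Graded modules are formed with the $\mathfrak m$-adic filtration unless another is specified. For real $\nu\ge 0$, $\mathfrak m^\nu$ means $\mathfrak m^{\lceil\nu\rceil}$. Results of [CSS] are quoted by their numbers in the arXiv version.

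## 1. Review of the uniform case

The group $H$ is $p$-valued, $R$ is complete, and
$$\operatorname{gr}R=\mathbb F_p[X_0,\dots,X_d],\qquad \operatorname{gr}\Omega=\mathbb F_p[X_1,\dots,X_d].$$
Here $X_0$ is the symbol of $p$, and $X_i$ is the symbol of $\exp(y_i)-1$ for any chosen basis $y_1,\dots,y_d$ of $\mathfrak h$ ([Ven, §3], [DDMS, Thm. 7.24]). In particular $R$ and $\Omega$ are noetherian Auslander regular domains. We use the following facts freely.

– If $N\subseteq M$, there is a $\kappa$ with $N\cap\mathfrak m^nM\subseteq\mathfrak m^{n-\kappa}N$ for all $n\ge\kappa$. This is the Artin–Rees property [LVO, Chap. II].

– We have $j(M)=d+1-\dim M$, where $\dim M$ is the Krull dimension of the graded module of any good filtration on $M$ [CSS, §2]. Hence $j(M)=\min\{j(N),j(M/N)\}$ for $N\subseteq M$.

– Restriction to an open subgroup does not change $j(M)$ [Jan, Lemma 2.3].

– The set $S=R\setminus pR$ is an Ore set [CSS, §4]. The non-zero left ideals of $\mathcal O=S^{-1}R$ are the $p^n\mathcal O$. Being $G$-stable, $S$ is also an Ore set in $\Lambda$.

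An $\Omega$-module is pseudo-null over $R$ exactly when it is torsion over $\Omega$. By Nakayama's lemma over $\mathcal O$, the condition $\mu(M)=0$ is therefore equivalent to $S^{-1}M=0$. So it passes to subquotients, and a $p$-primary module has $\mu=0$ if and only if it is pseudo-null. A torsion module $M$ without $p$-torsion has $\mu(M)=0$, since $S^{-1}M$ has finite length and no $p$-torsion.

Let $\mathcal A$ be the category of torsion $\Lambda$-modules modulo pseudo-null ones, and $Q$ the quotient functor. The objects of $\mathcal A$ have finite length, because this holds over $R$ [CSS, Remark 2.4]. Hence indecomposable objects have local endomorphism rings.

**Lemma 1.1.** *Let $M$ be a torsion $\Lambda$-module with $M_{\rm o}=0$, and let $M_b$ be its largest bounded $R$-submodule. Then $M_b$ is a $\Lambda$-submodule, and there is a $\Lambda$-submodule $M_f$ such that:*

*(i) $M_f\cap M_b=0$, and $M/(M_f\oplus M_b)$ is pseudo-null;*

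*(ii) every bounded $R$-subquotient of $M_f$ is pseudo-null;*

*(iii) $\mathfrak bM\subseteq M_f$.*

*Proof.* In the quotient category for $R$, the image of $M$ is uniquely the direct sum of a completely faithful object $\mathcal M_0$ and a bounded object $\mathcal M_1$ [CSS, Prop. 4.1]. The largest submodule of $M$ with image $\mathcal M_1$ is $M_b$. Let $M_f$ be the largest submodule with image $\mathcal M_0$. By uniqueness both are $G$-stable, and (i) and (ii) follow.

The modules $M/M_f$ and $M_b$ both represent $\mathcal M_1$ and have no non-zero pseudo-null submodule. The annihilator of such a module depends only on its image in the quotient category [CSS, beginning of §4]. This gives (iii). □

## 2. Arbitrary compact groups

We shall use the theorem of Ardakov and Brown [AB1, Thm. B] that $\mathbb F_p[[G]]$ is semiprime if and only if $G$ has no finite normal subgroup of order divisible by $p$.

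**Proposition 2.1.** *Let $M$ be a torsion $\Lambda$-module with $M_{\rm o}=0$. Assume that $G$ has no finite normal subgroup of order divisible by $p$, or that $\mu(M)=0$. Then $M$ contains a finite direct sum of cyclic submodules with pseudo-null quotient.*

*Proof.* Let $N$ be the $p$-primary submodule of $M$, and suppose $p^nN=0$. Then $p^nM\cong M/N$ has no $p$-torsion, so $\mu(p^nM)=0$ and $N\cap p^nM=0$. The quotient $M/(N\oplus p^nM)$ is $p$-primary with $\mu=0$, hence pseudo-null. It therefore suffices to treat two cases.

*The case $\mu(M)=0$.* Decompose $Q(M)$ into indecomposable subobjects, and represent them by submodules of $M$. The sum of these submodules is direct because $M_{\rm o}=0$. So we may assume that $Q(M)$ is indecomposable.

Let $\pi:\Lambda\otimes_RM\to M$ be multiplication, and define the $\Lambda$-linear map $\iota(x)=\sum_{g\in G/H}g\otimes g^{-1}x$. Then $\pi\iota$ is multiplication by $k$. This is an automorphism of $Q(M)$, as its kernel and cokernel are $p$-primary with $\mu=0$.

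By the theorem of [CSS] for $H$, there is a submodule $\bigoplus_iRw_i\subseteq M$ with pseudo-null quotient. Hence
$$Q(\Lambda\otimes_RM)=\bigoplus_iQ(\Lambda\otimes_RRw_i).$$
Accordingly $Q(\pi\iota)=\sum_i\epsilon_i$, where the endomorphism $\epsilon_i$ has image in $Q(\Lambda w_i)$. Since $\operatorname{End}Q(M)$ is local, some $\epsilon_i$ is invertible. For this $i$, the module $M/\Lambda w_i$ is pseudo-null.

*The case where $p^nM=0$ and $\mathbb F_p[[G]]$ is semiprime.* The ring $B=S^{-1}\Lambda/p^nS^{-1}\Lambda$ is artinian. Its quotient $B/pB$ is a localization of $\mathbb F_p[[G]]$ at non-zero-divisors, so is semiprime, hence semisimple. Thus the radical of $B$ is generated by the central element $p$.

If $U$ is an indecomposable projective left or right $B$-module, each $p^iU/p^{i+1}U$ is a quotient of the simple module $U/pU$. So $U$ is uniserial. By Nakayama's theorem [Nak], every finitely generated module over an artinian ring with this property is a direct sum of uniserial, hence cyclic, modules.

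Write $S^{-1}M=\bigoplus Bx_i$. The map $M\to S^{-1}M$ has pseudo-null kernel, so is injective. Clearing denominators, we may take $x_i\in M$. Then $M/\bigoplus\Lambda x_i$ is $p$-primary with $\mu=0$, hence pseudo-null. □

## 3. Generic elements

There is no hypothesis on $G$ or on the module in this section. Put $J=\mathfrak m\Lambda=\Lambda\mathfrak m$, so that $J^nM=\mathfrak m^nM$ for every $\Lambda$-module $M$.

**Proposition 3.1.** *Let $M$ be any finitely generated $\Lambda$-module. For all $v$ in a dense open subset of $M$, the submodule $\operatorname{ann}_\Lambda(v)\cdot(M/\Lambda v)$ of $M/\Lambda v$ is finite.*

Thus $M/\Lambda v$ is killed, up to a finite module, by the *two-sided* ideal generated by the left ideal $\operatorname{ann}_\Lambda(v)$. The proposition is the combination of the next two lemmas.

**Lemma 3.2.** *For all $v$ in a dense open subset of $M$, there is a $\kappa$ such that $C=M/\Lambda v$ satisfies*
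$$a\,\mathfrak m^nC\subseteq\mathfrak m^{2n-\kappa}C\qquad\text{for all }a\in\operatorname{ann}_\Lambda(v)\text{ and }n>\kappa.$$

*Proof.* Give submodules of $M$ the induced filtration. Let $U\subseteq M$ be non-empty and open. As $\operatorname{gr}M$ is noetherian, we can choose $v\in U$ for which $\operatorname{gr}(\Lambda v)\subseteq\operatorname{gr}M$ is maximal.

Choose $b_1,\dots,b_s\in\Lambda$ such that the $b_iv$ are non-zero and their symbols generate $\operatorname{gr}(\Lambda v)$ over $\operatorname{gr}R$. Choose $\kappa$ at least as large as the degrees of these symbols, and such that $v+\mathfrak m^{\kappa+1}M\subseteq U$.

Let $n>\kappa$ and $u\in\mathfrak m^nM$. Then $b_i(v+u)$ and $b_iv$ have the same symbol, so $\operatorname{gr}(\Lambda(v+u))\supseteq\operatorname{gr}(\Lambda v)$. By maximality, equality holds. In particular all elements near $v$ are again maximal in $U$, so it suffices to prove the stated inclusion for such a maximal $v$.

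The symbols of the $b_i(v+u)$ generate $\operatorname{gr}(\Lambda(v+u))$. By successive approximation, every element of $\Lambda(v+u)\cap\mathfrak m^nM$ is therefore of the form $b(v+u)$ with $b\in J^{n-\kappa}$. If $av=0$, this applies to $au=a(v+u)$, and gives
$$au=bv+bu\in\Lambda v+\mathfrak m^{2n-\kappa}M.\qquad\square$$

**Lemma 3.3.** *Let $C$ be a $\Lambda$-module and $a\in\Lambda$. Suppose that $a\,\mathfrak m^nC\subseteq\mathfrak m^{2n-\kappa}C$ for some $\kappa$ and all large $n$. Then $aC$ lies in the largest finite submodule of $C$.*

*Proof.* Let $z\in R$ have a $G$-invariant symbol $\bar z$ of degree $t\ge1$. We claim that
$$(1)\qquad [z^{p^r},J^n]\subseteq J^{\,n+tp^r+r+1}\qquad(n,r\ge0).$$
For $r=0$ this holds because $\operatorname{gr}R$ is commutative and $\bar z$ is invariant. Assume it for $r$. Let $\delta=[z^{p^r},\,\cdot\,]$, and let $\tau$ be right multiplication by $z^{p^r}$. These operators commute, and
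$$[z^{p^{r+1}},\,\cdot\,]=(\tau+\delta)^p-\tau^p=\sum_{i=1}^p\binom pi\delta^i\tau^{p-i}.$$
The operator $\delta^i\tau^{p-i}$ raises $J$-adic degree by at least $tp^{r+1}+i(r+1)$. For $i=1$ the coefficient $p\in J$ contributes one more. This proves (1) for $r+1$.

Now let $x\in C$ and $y=ax$. For large $r$, the hypothesis and (1) give
$$z^{p^r}y=az^{p^r}x+[z^{p^r},a]x\in\mathfrak m^{tp^r+r+1}C.$$
By the Artin–Rees property for $Ry\subseteq C$, it follows that $z^{p^r}y\in\mathfrak m^{tp^r+1}y$ for large $r$. So a power of $\bar z$ kills the cyclic module $\operatorname{gr}(Ry)$, formed with the filtration $\mathfrak m^ny$.

The group $G$ acts on $\operatorname{gr}R$ through a finite quotient, so $\operatorname{gr}R$ is finite over its invariants. Hence finitely many such $\bar z$ generate an ideal of finite index. It follows that $\operatorname{gr}(Ry)$ is finite, and therefore so are $Ry$ and $\Lambda y=\sum_{g\in G/H} gRy$. □

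## 4. Two-sided ideals

**Proposition 4.1.** *If $I$ is a non-zero two-sided ideal of $\Omega$, then $\dim\Omega/I\le d-e$.*

For $e=1$ this holds because $\Omega$ is a domain. So assume $e\ge2$; then $\mathfrak g$ has trivial centre. Suppose that the proposition fails. As $I$ contains a product of primes containing $I$, there is a prime ideal $P$ of $\Omega$ with
$$(2)\qquad d-e<\dim\Omega/P<d.$$
We shall derive a contradiction. Fix $s$ with $p^s\ge d$.

**Lemma 4.2.** *After replacing $H$ by some $H^{p^n}$ and $P$ by another prime satisfying (2), we may assume that $H=\tilde H^{p^s}$ for a uniform group $\tilde H$ which normalizes $P$.*

*Proof.* The quotient ring of $\Omega/P$ is a matrix ring $M_l(D)$ over a skew field. Put $\Omega_n=\mathbb F_p[[H^{p^n}]]$. Every $H$-stable ideal $K$ of $\Omega_n$ satisfies $K\Omega=\Omega K$. So if a product of two such ideals lies in $P$, one of them does. Consequently $P\cap\Omega_n$ is semiprime, and its minimal primes $P_1,\dots,P_q$ form one $H$-orbit.

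Let $K_i$ be the image of $\bigcap_{i'\ne i}P_{i'}$ in $M_l(D)$. Then $K_i^2\ne0$, and $K_iK_{i'}=0$ for $i\ne i'$. The right annihilators of $K_1+\dots+K_i$, for $0\le i\le q$, therefore decrease strictly. Hence $q\le l$.

Choose $t$ with $p^t\ge l$. An element of $H$ permutes the $P_i$ in cycles of $p$-power length at most $l$. So $\tilde H=H^{p^t}$, which consists of $p^t$-th powers, normalizes each $P_i$, whatever $n$ is. Take $n=t+s$.

Finally, $\Omega/P$ contains $\Omega_n/(P\cap\Omega_n)$ and is finitely generated over it. As the $P_i$ are conjugate, $\dim\Omega_n/P_1=\dim\Omega/P$. □

We make this replacement until the end of the proof of Prop. 4.1. Put $A=\Omega/P$, and let $\deg a=\sup\{n:a\in\mathfrak m^nA\}$. For $y\in\mathfrak h$ define
$$u_r(y)=\exp(p^ry)-1=(\exp(y)-1)^{p^r}\in A,\qquad \rho(y)=\liminf_{r\to\infty}p^{-r}\deg u_r(y)\in[1,\infty].$$
In a uniform group, $\exp(p^ry)\exp(p^ry')\equiv\exp(p^r(y+y'))$ modulo $H^{p^{2r}}$ [DDMS, §4.3]. Hence
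$$(3)\qquad(1+u_r(y))(1+u_r(y'))\equiv1+u_r(y+y')\pmod{\mathfrak m^{p^{2r}}A}.$$
It follows that $\mathfrak h_\lambda=\{y:\rho(y)\ge\lambda\}$ is a $\mathbb Z_p$-submodule for each $\lambda\le\infty$. It is stable under $\operatorname{Ad}(\tilde H)$. Clearly also $\rho(py)=p\rho(y)$.

We have $\mathfrak h_\infty=0$. Otherwise $\mathfrak h_\infty$ is a direct summand of $\mathfrak h$ spanning a non-zero ideal of $\mathfrak g$, so it contains $e$ members $y_1,\dots,y_e$ of a basis of $\mathfrak h$. As $\rho(y_i)>1$, the variables $X_1,\dots,X_e$ are nilpotent in $\operatorname{gr}A$. This contradicts (2).

Since $\mathfrak h_\lambda\supseteq p^n\mathfrak h$ when $p^n\ge\lambda$, the values of $\rho$ on $\mathfrak h\setminus\{0\}$ form an increasing sequence tending to infinity. Fix such a value $\lambda$, and let $\lambda^+$ be the next one. Then $\mathfrak h_\lambda/\mathfrak h_{\lambda^+}$ is an $\mathbb F_p$-vector space of dimension at most $d$. The pro-$p$ group $\tilde H$ acts unipotently on it, so $H=\tilde H^{p^s}$ acts trivially.

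Let $y_1,\dots,y_n\in\mathfrak h_\lambda$ now denote lifts of a basis of this space, and let $f_1,\dots,f_n:\mathfrak h_\lambda\to\mathbb F_p$ be the coordinate functions. Call a sequence $(a_r)$ in $A$ *negligible* if $\liminf p^{-r}\deg a_r>\lambda$.

**Lemma 4.3.** *There are $\lambda'>\lambda$ and $r_0$ such that, for all $r\ge r_0$ and all $y\in\mathfrak h_\lambda$,*
$$u_r(y)\equiv\sum_{i=1}^nf_i(y)u_r(y_i)\pmod{\mathfrak m^{\lambda'p^r}A}.$$
*Moreover, the $u_r(y_i)$ are central modulo $\mathfrak m^{\lambda'p^r}A$.*

*Proof.* Let $y_{n+1},\dots,y_{n+d}$ be a basis of $\mathfrak h_{\lambda^+}$, and take $\lambda<\lambda'<\min\{2\lambda,\lambda^+\}$. Write $y=\sum\alpha_iy_i$ with $\alpha_i\in\mathbb Z_p$. By (3),
$$1+u_r(y)\equiv\prod_{i=1}^{n+d}(1+u_r(y_i))^{\alpha_i}\pmod{\mathfrak m^{p^{2r}}A}.$$
For $r$ large, independently of $y$, the ideal $\mathfrak m^{\lambda'p^r}A$ contains $\mathfrak m^{p^{2r}}A$, all products $u_r(y_i)u_r(y_{i'})$, and all $u_r(y_i)$ with $i>n$. The binomial expansion gives the congruence. Applying it to $y=\operatorname{Ad}(h)y_i$ gives $hu_r(y_i)h^{-1}\equiv u_r(y_i)$ for all $h\in H$. □

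**Lemma 4.4.** *If $a_1,\dots,a_n\in A$ and the sequence $\sum_iu_r(y_i)a_i$ is negligible, then all $a_i$ are zero.*

*Proof.* By Lemma 4.3, the tuples with this property form a sub-bimodule $B$ of $A^n$. Suppose $B\ne0$. Let $T$ be a minimal support of a non-zero element of $B$, say with $1\in T$, and let $B_T$ consist of the elements of $B$ supported in $T$. An element of $B_T$ is determined by its first coordinate. These coordinates form a non-zero ideal of the prime noetherian ring $A$, so there is $(b_i)\in B_T$ such that $b=b_1$ is a non-zero-divisor.

For $a\in A$, the tuple $(bab_i-b_iab)_i$ lies in $B_T$ and has first coordinate zero. Hence $bab_i=b_iab$. Put $z_i=b^{-1}b_i$ in the simple artinian quotient ring of $A$, so that $ab_i=z_iab$. Taking $a=1$ gives $b_i=z_ib$, and then $az_i=z_ia$ for all $a$. So the $z_i$ lie in the centre of the quotient ring, which is a field.

Put $E=\sum Az_i$ and $s_r=\sum u_r(y_i)z_i\in E$. Let $E^p=\sum Az_{i_1}\cdots z_{i_p}$. Then $Eb\subseteq A$ and $E^pb^p\subseteq A$. The sequence $s_rb$ is negligible. Applying the Artin–Rees property to $Eb\subseteq A$ and cancelling $b$, we find $\nu>\lambda$ with
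$$(4)\qquad s_r\in\mathfrak m^{\nu p^r}E\qquad\text{for large }r.$$
Hence $s_r^p\in\mathfrak m^{\nu p^{r+1}}E^p$. By (3), the $u_r(y_i)$ commute with each other modulo $\mathfrak m^{p^{2r}}A$, so
$$s_r^p\equiv\sum_iu_{r+1}(y_i)z_i^p\pmod{\mathfrak m^{p^{2r}}E^p}.$$
Multiplying on the right by $b^p$, we see that $(z_i^pb^p)_i\in B_T$. The tuple $(z_ib^p)_i$ also lies in $B_T$, and has the same first coordinate. Therefore $z_i^p=z_i$, that is, $z_i\in\mathbb F_p$.

Now $E=A$, and $(s_r)$ is negligible by (4). Choose $y\in\mathfrak h_\lambda$ with $f_i(y)=z_i$ for all $i$. Lemma 4.3 gives $\rho(y)>\lambda$, which contradicts $f_1(y)=1$. □

*Proof of Prop. 4.1.* Regard $\Omega$ as the algebra of $\mathbb F_p$-valued measures on $H$. A locally constant function $f:H\to\mathbb F_p$ multiplies measures; this is the continuous linear map $\xi\mapsto f\cdot\xi$ with $f\cdot h=f(h)h$.

For $x\in\mathfrak h$ put $\delta_x(h)=x-\operatorname{Ad}(h)x$. For each value $\lambda$ of $\rho$, put $U_{x,\lambda}=\delta_x^{-1}(\mathfrak h_\lambda)$. This is an open subgroup of $H$, being the stabilizer of $x$ in $\mathfrak h/\mathfrak h_\lambda$. We claim that $P$ is stable under multiplication by its characteristic function.

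For the least value $\lambda$ we have $U_{x,\lambda}=H$. Assume the claim for $\lambda$, and put $\gamma_r=\exp(p^rx)$. For $h\in U_{x,\lambda}$ and large $r$, (3) and Lemma 4.3 give
$$\gamma_rh\gamma_r^{-1}-h=\bigl(\exp(p^rx)\exp(-p^r\operatorname{Ad}(h)x)-1\bigr)h\equiv\sum_iu_r(y_i)\,f_i(\delta_x(h))\,h$$
in $A$ modulo $\mathfrak m^{\lambda'p^r}A$, uniformly in $h$.

Let $\xi\in P$ be supported on $U_{x,\lambda}$, and integrate this congruence against $\xi$. The left side becomes zero in $A$. Hence $\sum_iu_r(y_i)\bigl((f_i\circ\delta_x)\cdot\xi\bigr)$ is negligible, and Lemma 4.4 gives $(f_i\circ\delta_x)\cdot\xi\in P$ for all $i$. On $U_{x,\lambda}$, the characteristic function of $U_{x,\lambda^+}$ is $\prod_i(1-(f_i\circ\delta_x)^{p-1})$. This proves the claim for $\lambda^+$, and so for all $\lambda$.

The intersection of all the $U_{x,\lambda}$ is the kernel of $\operatorname{Ad}$ on $H$, which is trivial because $\mathfrak g$ has trivial centre. By compactness, their finite intersections form a basis of neighbourhoods of $1$. Take $0\ne\xi\in P$. There are such a finite intersection $U$ and an $h\in H$ with $\xi(hU)\ne0$. Then $1_U\cdot(h^{-1}\xi)$ lies in $P$ and has non-zero augmentation, so it is a unit. This contradiction completes the proof. □

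We return to our original $H$.

**Corollary 4.5.** *Let $\mathfrak a$ be a two-sided ideal of $R$ not contained in $pR$. Then $j(N)\ge e$ for every $R$-module $N$ killed by $\mathfrak a$.*

*Proof.* By Prop. 4.1, modules killed by $\mathfrak a+pR$ have $j\ge e+1$. So does the $p$-primary submodule of $N$, and we may assume that $N\neq0$ has no $p$-torsion. Put $E=\operatorname{Ext}_R^{j(N)}(N,R)$. By Nakayama's lemma $E/pE\ne0$, and this module embeds in $\operatorname{Ext}_R^{j(N)+1}(N/pN,R)$. Hence $j(N)+1\ge j(N/pN)\ge e+1$. □

## 5. Proof of the Structure Theorem

We may assume that $M_{\rm o}=0$. Let $M_f$ and $M_b$ be as in Lemma 1.1. Apply Prop. 3.1 to the group $H$ and the $R$-module $M_f$. We obtain $v\in M_f$ such that $\mathfrak a_0(M_f/Rv)$ is finite, where $\mathfrak a_0=\operatorname{ann}_R(v)R$. For large $t$, the ideal $\mathfrak a=\mathfrak m^t\mathfrak a_0$ therefore satisfies
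$$\mathfrak aM_f\subseteq Rv.$$
As $M$ is torsion, $\mathfrak a_0\ne0$. Thus $R/\mathfrak a_0$ is a bounded quotient of $Rv$, and it is pseudo-null by Lemma 1.1(ii). Since $\mathfrak a_0/\mathfrak a$ is finite, $R/\mathfrak a$ is pseudo-null as well. In particular $\mathfrak a\not\subseteq pR$, and Cor. 4.5 gives $j(R/\mathfrak a)\ge c(G)$.

By Prop. 2.1, there is a submodule $\bigoplus_{i=2}^m\Lambda v_i\subseteq M_b$ with pseudo-null quotient. We take for $(*)$ the inclusion
$$\Lambda v\oplus\bigoplus_{i=2}^m\Lambda v_i\subseteq M.$$
Its cokernel $Z$ is pseudo-null by Lemma 1.1(i). By Lemma 1.1(iii), $\mathfrak a\mathfrak bM\subseteq\mathfrak aM_f\subseteq\Lambda v$. This proves (i).

If $e=1$, nothing remains to be shown. Suppose $e\ge2$, and write a non-zero element of $\mathfrak b$ as $p^ns$ with $s\in S$. The annihilator of $p^nM_b$ contains $s$. By Cor. 4.5, $p^nM_b$ is pseudo-null, hence zero. So $p^n\in\mathfrak b$, and $\mathfrak a$ kills $p^nZ$. If $\mu(M)=0$, the $p$-primary module $M_b$ is itself pseudo-null, hence zero. In that case $\mathfrak b=R$ and $m=1$. This proves (ii) and (iii). □

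When $\mu(M)=0$ there is no need to discard $M_{\rm o}$, and the relations can be controlled too.

**Proposition 5.1.** *Let $G$ be any infinite compact $p$-adic Lie group, and $M$ a $\Lambda$-module with $\mu(M)=0$. Then there are $f,g\in\Lambda$ and a homomorphism*
$$\Lambda/(\Lambda f+\Lambda g)\longrightarrow M$$
*whose kernel and cokernel have codimension at least $e(G)$.*

*Proof.* Choose $v\in M$ by Prop. 3.1 applied over $R$. As $S^{-1}M=0$, some $f\in S$ kills $v$. The ideal $RfR$ kills $M/Rv$ up to a finite module, so $j(M/\Lambda v)\ge e$ by Cor. 4.5.

Put $L=\operatorname{ann}_\Lambda(v)$. Since $f$ is a unit of $S^{-1}\Lambda$, we have $\mu(L/\Lambda f)=0$. The first step, applied to $L/\Lambda f$, gives $g\in L$ with $j(L/(\Lambda f+\Lambda g))\ge e$. □

## 6. Proof of the Optimality Theorem

Part (a) is the following proposition.

**Proposition 6.1.** *If $G$ has a finite normal subgroup $\Delta$ of order divisible by $p$, there is a $\Lambda$-module $M$ killed by $p^2$ which admits no sequence $(*)$ with $Z$ pseudo-null.*

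*Proof.* Let $\sigma\in\Delta$ have order $p$. It centralizes $H$, because $[H,\Delta]\subseteq H\cap\Delta=1$. Let $\mathfrak q=(p,T)\subset\mathbb Z_p[[T]]$ and $V=\mathfrak q^k/\mathfrak q^{k+2}$. As $(1+T)^p-1\in\mathfrak q^2$, we can let $\sigma$ act on $V$ as $1+T$.

We first show that $\operatorname{End}_{\mathbb Z_p[\sigma]}(V)$ is local with residue field $\mathbb F_p$. An endomorphism induces a linear map $\alpha$ on $V/\mathfrak qV$, the space of forms of degree $k$ in $\mathbb F_p[X,Y]$. It satisfies $Y\alpha(Xw)=X\alpha(Yw)$ for all forms $w$ of degree $k-1$. So $\alpha$ is multiplication by a fixed rational function. The denominator of this function divides both $X^k$ and $Y^k$, so $\alpha$ is a scalar. The endomorphisms with $\alpha=0$ form an ideal of square zero, which proves the assertion.

Since $\mathcal O$ is flat over $\mathbb Z_p$, the endomorphism ring of the $\mathcal O[\sigma]$-module $\mathcal O\otimes_{\mathbb Z_p} V$ is $\mathcal O^{\rm op}\otimes\operatorname{End}_{\mathbb Z_p[\sigma]}(V)$. Modulo a nilpotent ideal this is the skew field $(\mathcal O/p\mathcal O)^{\rm op}$. So $\mathcal O\otimes V$ is indecomposable. It needs at least $k+1$ generators over $\mathcal O$.

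Take $M=\Lambda\otimes_{\mathbb Z_p[\sigma]}V$. Over $R$ it is a sum of modules $R/p^iR$, so $M_{\rm o}=0$. Over $R[\sigma]$ it has $R\otimes V$ as a direct summand. A sequence $(*)$ with $Z$ pseudo-null would give an isomorphism $S^{-1}M\cong\bigoplus S^{-1}(\Lambda/L_i)$ of $\mathcal O[\sigma]$-modules of finite length. By the Krull–Schmidt theorem, $\mathcal O\otimes V$ would be a summand of some $S^{-1}(\Lambda/L_i)$. But the latter is generated by $k$ elements over $\mathcal O$. □

For (b) we show more, namely that every prime of codimension at least two is forced into the error term of some module.

**Proposition 6.2.** *Let $P$ be a prime ideal of $R$ with $j(R/P)\ge2$. There is a torsion $\Lambda$-module $M$ with $\mu(M)=0$ such that, in every sequence $(*)$, we have $\operatorname{ann}_R(Z)\subseteq P$ and $j(Z)\le j(R/P)$.*

*Proof.* The ideal of symbols of $P$ has height at least two in $\operatorname{gr}R$. By homogeneous prime avoidance, and after taking powers, we find $x_1,x_2\in P$ whose symbols $\bar x_1,\bar x_2$ are coprime and of the same degree $t\ge1$. Take $n>k^2t$. Choose $\Theta\in M_n(\mathbb Z_p)$ whose characteristic polynomial is irreducible modulo $p$, with a root $\theta\in\mathbb F_{p^n}$. Put
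$$W=R^n/R^n(x_1I_n-x_2\Theta).$$

The determinant $F$ of $\bar x_1I_n-\bar x_2\bar\Theta$ is the norm of $\bar x_1-\theta\bar x_2$. The conjugates of this form are pairwise coprime. So the norm of each of its irreducible factors is irreducible over $\mathbb F_p$. Hence $F\ne0$ has at most $t$ irreducible factors, counted with multiplicity, and $X_0$ is not among them.

Since $F\neq0$, the module $\operatorname{gr}W$ is the cokernel of the injective matrix $\bar x_1I_n-\bar x_2\bar\Theta$. Its associated primes therefore have height one, and the sum of its lengths at these primes is at most $t$. It follows that $W_{\rm o}=0$, and that $W$ has length at most $t$ modulo pseudo-null modules. As $X_0\nmid F$, the module $W/pW$ is torsion over $\Omega$, so $\mu(W)=0$.

Let $M=\Lambda\otimes_RW$. Over $R$ this is a direct sum of $k$ conjugates of $W$. So $M_{\rm o}=0$, $\mu(M)=0$, and a sequence $(*)$ has at most $kt$ non-zero summands. Their sum is generated over $R$ by $k^2t<n$ elements. On the other hand, $M$ maps $R$-linearly onto $W$, and hence onto $(R/P)^n$. Thus $Z$ has a quotient $Y$ which is a non-torsion module over the prime ring $R/P$. A finite direct sum of copies of $Y$ contains a copy of $R/P$, and both assertions follow. □

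An ideal of $\mathfrak g$ of dimension $e$ determines a uniform quotient $\bar H$ of $H$ of dimension $d-e$ [DDMS, Thm. 9.10]. Let $P$ be the kernel of $R\to\mathbb Z_p[[\bar H]]$ if $e\ge2$, and the kernel of $R\to\mathbb F_p[[\bar H]]$ if $e=1$. Then $P$ is prime and $j(R/P)=c(G)$. This proves (b), and also (c) when $c(G)=2$. The remaining cases of (c) are covered by the next result.

**Proposition 6.3.** *If $d\ge3$, there is a $\Lambda$-module $M$ killed by $p$ for which $j(Z)\le2$ in every sequence $(*)$.*

*Proof.* Let $W$ be the kernel of a minimal surjection $\Omega^n\to\mathfrak m^t\Omega$, with $t$ so large that $n-1>k$. Then $W$ is a reflexive $\Omega$-module of rank $n-1$.

We claim that $W$ is indecomposable. For $i\ge1$ we have
$$\operatorname{Ext}^i_\Omega(W,\Omega)=\operatorname{Ext}_\Omega^{i+2}(\Omega/\mathfrak m^t\Omega,\Omega).$$
This vanishes for $i\ne d-2$. For $i=d-2$ it is indecomposable, since $\operatorname{Ext}^d_\Omega(-,\Omega)$ is a duality on finite modules. So in any decomposition of $W$ into two summands, one has no higher Ext groups into $\Omega$, and is therefore free. But $\operatorname{Ext}^2_\Omega(\Omega/\mathfrak m^t\Omega,\Omega)=0$, so every map $W\to\Omega$ extends to $\Omega^n$. As $W\subseteq\mathfrak m\Omega^n$, no such map is surjective. This proves the claim.

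Let $M=\Lambda\otimes_RW$. It is reflexive over $\Omega$, so $M_{\rm o}=0$. If $j(Z)\ge3$ in $(*)$, then $\operatorname{Ext}^i_\Omega(Z,\Omega)=0$ for $i=0,1$. Taking double duals over $\Omega$ gives $M\cong\bigoplus(\Lambda/L_i)^{**}$, where each summand has rank at most $k$. But $W$ is an indecomposable summand of $M$ of larger rank. This contradicts the Krull–Schmidt theorem for finitely generated modules over the compact ring $\Omega$. □

## 7. Examples from reductive groups and elliptic curves

**Example 7.1.** Suppose that $\mathfrak g$ is simple, so that $e=d$, and that $\mu(M)=0$. Then the ideal $\mathfrak a$ of §5 kills $Z$, and $R/(\mathfrak a+pR)$ is finite by Prop. 4.1. Hence there is an exact sequence
$$0\to\Lambda/L\to M/M_{\rm o}\to Z\to0$$
with $Z$ finitely generated over $\mathbb Z_p$. By Prop. 6.2, $Z$ cannot always be made finite.

The groups arising in arithmetic often have infinite centre, and then $c(G)=2$. Nevertheless, part (i) of the Structure Theorem constrains the error term severely. Suppose that $\mathfrak g=\mathfrak s\oplus\mathbb Q_p$ with $\mathfrak s$ simple. We may choose $H=H'\times\Gamma$, where $H'$ has Lie algebra $\mathfrak s$ and $\Gamma\cong\mathbb Z_p$. Let $\mathfrak n$ be the maximal ideal of $\Lambda(\Gamma)$.

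**Proposition 7.2.** *In this situation, and under the hypotheses of the Structure Theorem, the sequence $(*)$ can be chosen so that $\mathfrak n^l\mathfrak bZ$ is finitely generated over $\Lambda(\Gamma)$ for some $l$.*

*Proof.* The ideal $\mathfrak a$ contains a product of primes containing it, each of codimension at least two. Now $R/\mathfrak nR=\mathbb F_p[[H']]$ is a domain of codimension two. A strict inclusion of primes strictly increases codimension, since the larger one contains a non-zero-divisor modulo the smaller. So each of our primes either equals $\mathfrak nR$ or is not contained in it.

As $\mathfrak n$ is central in $R$, it follows that $\mathfrak a\supseteq\mathfrak a'\mathfrak n^l$ for some $l$ and some two-sided ideal $\mathfrak a'\not\subseteq\mathfrak nR$. By Prop. 4.1 for $H'$, the ring $R/(\mathfrak a'+\mathfrak nR)$ is finite. By the topological Nakayama lemma, $R/\mathfrak a'$ is finitely generated over $\Lambda(\Gamma)$. Finally, $\mathfrak n^l\mathfrak bZ$ is a finitely generated $R/\mathfrak a'$-module. □

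**Example 7.3.** Let $E$ be an elliptic curve without complex multiplication over a number field $F$, and let $G=\operatorname{Gal}(F(E_{p^\infty})/F)$. By Serre's theorem [Se], $G$ is open in $GL_2(\mathbb Z_p)$. A finite normal subgroup of $G$ has open centralizer, so it consists of scalar roots of unity. Hence every finitely generated torsion $\Lambda(G)$-module admits a sequence $(*)$ with $Z$ pseudo-null if and only if $p$ is odd, or $p=2$ and $-1\notin G$. No extension of the base field is needed.

In these cases the theorem applies to the dual Selmer group of [CSS, §7] whenever that module is torsion. If it is also completely faithful, then $\mathfrak n^lZ$ is finitely generated over the Iwasawa algebra of the centre.
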